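# Warped cones and the coarse Baum–Connes conjecture beyond free actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sparse and unified warped cones of a strongly ergodic action on any compact metric space violate the coarse Baum–Connes conjecture, provided the group has property A and the stabilizers are amenable. For free actions, coarse embeddability or lacunary hyperbolicity of the group suffices. Some hypothesis on stabilizers is necessary: we construct an area-preserving bi-Lipschitz action on the 2-torus with spectral gap whose warped cone satisfies the coarse Baum–Connes conjecture. This disproves a conjecture of Druţu and Nowak, and gives an expander whose coarse assembly map is an isomorphism.

## 1. Introduction

Let $\Gamma$ be a countable group with a proper integer-valued length function $\ell$ and balls $B_r$. Let it act by homeomorphisms on a compact metric space $(X,d)$ of diameter at most 2. For $t\ge1$, let $d^t_\Gamma(x,x')$ be the infimal cost of a chain from $x$ to $x'$, where a step $y\to y'$ costs $t\,d(y,y')$ and a step $y\to gy$ costs $\ell(g)$. For nonempty closed $A\subset[1,\infty)$, let $\mathcal O^A=X\times A$ with the metric
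$$d_\Gamma((x,t),(x',t'))=d_\Gamma^{\min(t,t')}(x,x')+|t-t'|.$$
For $A=[1,\infty)$ this is Roe's *unified warped cone* $\mathcal O$ [R]. We call $A=\{t_1<t_2<\cdots\}$, and also $\mathcal O^A$, *sparse* if $t_{n+1}-t_n\to\infty$. We study the coarse assembly map
$$\mu:KX_*(\mathcal O^A)\longrightarrow K_*(C^*(\mathcal O^A)).$$

### Previous results

Druţu and Nowak [DN, Conjecture 7.7] conjectured that $\mu$ is not surjective for $\mathcal O$ whenever a finitely generated group acts by Lipschitz homeomorphisms, preserving a probability measure, with spectral gap. The measure is assumed upper uniform, which is equivalent to being non-atomic. The strongest results I know in this direction are these.

* Li, Vigolo and Zhang [LVZ, Theorem G], extending Sawicki [S], prove non-surjectivity for sparse cones of **free, Lipschitz**, strongly ergodic actions. They assume that either $\Gamma$ has property A and $X$ is a manifold, or $\Gamma$ has finite asymptotic dimension and $X$ is ultrametric. Their general version [LVZ, Theorem 5.14] assumes freeness and operator norm localization for a $\Gamma$-cover of the cone.
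* Kitsios, Schick and Vigolo [KSV] prove non-surjectivity in degree 1 for the unified cone of a **free**, strongly ergodic action of a property A group by diffeomorphisms of a compact manifold.

Strong ergodicity is equivalent to the asymptotic expansion of [LVZ]. All these proofs use Higson's comparison of two traces, one of which lives on a covering space.

### New results

**Theorem A.** *Suppose the action preserves the class of a non-atomic Borel probability measure $\nu$ and is strongly ergodic. Assume one of the following:*

1. *$\Gamma$ has property A and all point stabilizers are amenable;*
2. *the action is free, and $\Gamma$ coarsely embeds in Hilbert space or is lacunary hyperbolic;*
3. *$\Gamma\le SL_2(\mathbb Z)$ acts linearly on $X=\mathbb T^2$.*

*Then, for every sparse cone, the class of the Druţu–Nowak projection $p$ has infinite order in $\operatorname{coker}\mu$. For the unified cone, the class of an explicit unitary $u$ has infinite order in $\operatorname{coker}\mu$.*

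The elements $p$ and $u$ are defined in Section 2. Cases 1 and 2 need no Lipschitz, manifold, bounded geometry or norm localization hypothesis. Case 1 includes every countable subgroup of $SO(3)$ acting on $S^2$ with spectral gap, since linear groups have property A [GHW]. None of these actions is free. Case 2 includes groups containing expanders.

**Theorem B.** *There is a group $\Gamma$ of area-preserving bi-Lipschitz homeomorphisms of $\mathbb T^2$, generated by $SL_2(\mathbb Z)$ and two explicit shears, which has spectral gap and for which $\mu$ is an isomorphism for every $\mathcal O^A$. In particular,*
$$KX_*(\mathcal O)=K_*(C^*(\mathcal O))=0,$$
*and the Druţu–Nowak conjecture is false.*

These cones have bounded geometry [R]. Replacing $\Gamma$ by a free group on its generators does not change them. So the stabilizer hypothesis in case 1 cannot be dropped.

**Corollary C.** *There is an explicit bounded-degree expander whose coarse disjoint union satisfies the coarse Baum–Connes conjecture.*

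Expanders are the classical source of counterexamples to that conjecture [HLS], and I know of no earlier expander that satisfies it.

Our shears are not $C^1$. The restriction of the Druţu–Nowak conjecture to volume-preserving diffeomorphisms, which is the version displayed in [KSV], is proved here under the hypotheses of Theorem A but is not decided in general.

**Method.** We replace the trace on a cover by a pairing with a slowly varying family of Bott projections, built from embeddings that exist only locally. Slowly varying Bott elements are familiar from [Y2, KY]. Patching local data over a convex parameter space is inspired by [H, STY]. The unitary $u$ is suggested by the remarks on "ghost unitaries" in [KSV].

## 2. Preliminaries

For $E\subset X\times X$, write $E[x]=\{x':(x,x')\in E\}$, and write $E^k$ for the $k$-fold composite. For finite $F\subset\Gamma$, put $R_F=\{(x,gx):x\in X,\ g\in F\}$. For closed $E_0$ containing the diagonal, put
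$$\mathcal P(E_0)=\{\alpha\in\operatorname{Prob}(X):\operatorname{supp}\alpha\times\operatorname{supp}\alpha\subset E_0\}.$$
This set is weak-* compact and contains the point masses $\delta_x$.

**Lemma 2.1.** *Let $r\in\mathbb N$ and let $E$ be a neighbourhood of $R_{B_r}$. For all large $t$, the inequality $d_\Gamma((x,t),(x',t'))\le r$ implies $(x,x')\in E$.*

*Proof.* In a chain of cost less than $r+1$, the group steps have total length at most $r$. After merging consecutive metric steps, there are at most $r+1$ of them, each of $d$-length at most $(r+1)/(t-r)$. Now use uniform continuity of the finitely many elements of $B_r$. ∎

Since $\mathcal O^{\mathbb N}$ is coarsely dense in $\mathcal O$, for Theorem A we may take $A$ sparse or $A=\mathbb N=\{1,2,\dots\}$. Fix $x_0\in X$. For each $t\in A$, choose a finite Borel partition $\{C_z\}_{z\in Z_t}$ of $X$ with $z\in C_z$, $\operatorname{diam}C_z\le1/t$ and $x_0\in Z_t$. The set $Z=\bigcup_tZ_t\times\{t\}$ is locally finite and coarsely dense in $\mathcal O^A$.

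We use the Roe algebra $C^*(Z)$ on $\mathcal H=\ell^2(Z)\otimes\ell^2(\mathbb N)$. Fix orthonormal $h,h'\in\ell^2(\mathbb N)$, and set
$$\xi_t=\sum_{z\in Z_t}\nu(C_z)^{1/2}\delta_{(z,t)},\qquad p=\bigoplus_t\xi_t\xi_t^*\otimes hh^*.$$
When $A=\mathbb N$, put $\omega_n=\xi_n\otimes h$ and $\omega_{1-n}=\delta_{(x_0,n)}\otimes h'$ for $n\ge1$. Let $u$ send $\omega_n$ to $\omega_{n+1}$ for all $n\in\mathbb Z$, and fix the orthogonal complement of these vectors.

An operator $T$ on $L^2(X,\nu)$ has *dynamical propagation at most $k$* if $\chi_CT\chi_{C'}=0$ whenever $\nu(B_kC\cap C')=0$. Strong ergodicity enters only through the following result.

**Theorem 2.2** [LVZ, Corollary 4.14]. *For a strongly ergodic measure-class-preserving action on a probability space, the projection $P_X$ onto the constants is a norm limit of operators of finite dynamical propagation.*

Let $V_t:\ell^2(Z_t)\to L^2(X,\nu)$ send $\delta_z$ to the normalized indicator of $C_z$, or to 0 if $C_z$ is null. Then $V_{t'}^*P_XV_t=\xi_{t'}\xi_t^*$. If $T$ has dynamical propagation at most $k$, then $V_{t'}^*TV_t$ has propagation at most $k+2+|t-t'|$. Taking $t'=t$ and $t'=t+1$ gives
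$$p\in C^*(Z),\qquad u-1\in C^*(Z).$$
The maps $V_t$ identify $[p]$ with the Druţu–Nowak class of [LVZ].

## 3. Degree-one maps with small supports

Let $S^m$ be the unit sphere of $\mathbb R^{m+1}$, with south pole $*$.

**Lemma 3.1.** *Let $E\subset X\times X$ be open and symmetric, let $E_0\subset E$ be closed and contain the diagonal, and let $0<\varepsilon<1$. Suppose that for each $z\in X$ there is a continuous $f_z:X\to\mathbb R^{M_z}$ such that, for $x,x'\in E^{12}[z]$,*
$$\begin{aligned}(x,x')\in E_0&\ \Longrightarrow\ |f_z(x)-f_z(x')|\le\varepsilon,\\ |f_z(x)-f_z(x')|\le6&\ \Longrightarrow\ (x,x')\in E.\end{aligned}\tag{3.1}$$
*Then there are an even $m\geq 2$ and a continuous $\Phi:\mathcal P(E_0)\times S^m\to S^m$ such that:*

* (a) *$|\Phi(\alpha,w)-\Phi(\delta_x,w)|\le\pi\varepsilon$ whenever $x\in\operatorname{supp}\alpha$;*
* (b) *if $\Phi(\delta_x,w)\ne*$ and $\Phi(\delta_{x'},w)\ne*$, then $(x,x')\in E$;*
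* (c) *$\Phi$ is homotopic to the projection $(\alpha,w)\mapsto w$.*

The parameter $w$ will be a pair $(y,v)$. Here $y$ selects a weighted combination of the charts $f_z$, and $v$ is a position in the combined chart. An equation $y=c(y,v)$ forces the selected charts to be centred near that position. This equation does not involve $\alpha$, so it costs nothing in (a).

*Proof.* **Step 1: combining charts.** Choose a finite $Y\subset X$ with $X=\bigcup_{z\in Y}E[z]$. A rescaled partition of unity gives a continuous map
$$\theta:X\to\Delta=\Big\{q\in[0,\infty)^Y:\sum_zq_z=5|Y|\Big\}$$
such that $\theta_z(x)>0$ implies $x\in E[z]$. Put $V=\bigoplus_{z\in Y}\mathbb R^{M_z}$ and $\mathbb R^m=\mathbb R^Y\oplus V$. Enlarge one $M_z$ if necessary to make $m$ even. For $y\in\mathbb R^Y$, define
$$a_z(y)=\frac{(y_z-2)_+}{\max\{1,(\sum_{z'}(y_{z'}-2)_+^2)^{1/2}\}},\qquad F_y(x)=(a_z(y)f_z(x))_{z\in Y}\in V.$$
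Extend $\theta$ and $F_y$ to measures by integration. Let $\Omega\subset\mathcal P(E_0)\times\mathbb R^m$ consist of the $(\alpha,y,v)$ such that

1. $\max_zy_z>3$;
2. $\alpha(E^3[z])>0$ for every $z$ with $y_z\ge2$;
3. $|v-F_y(\alpha)|<2$.

This set is open, because each $E^3[z]$ is open.

Assume conditions 1 and 2, and put $N(y)=\bigcup_{a_z(y)>0}E^4[z]$. Whenever $a_z(y)>0$, we have $\operatorname{supp}\alpha\subset E^4[z]$. Hence $N(y)\subset E^{12}[z]$ for every such $z$. Since $\sum_za_z(y)^2=1$, the map $F_y$ satisfies both implications (3.1) on $N(y)$. In particular,
$$|F_y(\alpha)-F_y(x)|\le\varepsilon\qquad(x\in\operatorname{supp}\alpha).\tag{3.2}$$

**Step 2: recentring.** For $j\in Y$, define a continuous function on $\mathbb R^m$ by
$$\tilde c_j(y,v)=\sum_za_z(y)\sup_{x\in E^4[z]}\theta_j(x)\,\big(3-|v-F_y(x)|\big)_+.$$
Let $(\alpha,y,v)\in\Omega$. By (3.2), $|v-F_y(x')|<3$ for every $x'\in\operatorname{supp}\alpha$. So $\tilde c(y,v)\ne0$. Let $c(y,v)$ be its positive multiple in $\Delta$.

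If $c_j(y,v)>0$, some $x\in N(y)\cap E[j]$ has $|v-F_y(x)|<3$. By Step 1, $(x,x')\in E$ for all $x'\in\operatorname{supp}\alpha$, so $\operatorname{supp}\alpha\subset E^2[j]$. The same inclusion holds if $\theta_j(\alpha)>0$. Thus, for $s\in[0,1]$, the vector $q_s=(1-s)c(y,v)+s\theta(\alpha)\in\Delta$ satisfies
$$(q_s)_j>0\ \Longrightarrow\ \operatorname{supp}\alpha\subset E^2[j].\tag{3.3}$$

**Step 3: collapsing.** On $\Omega$, put
$$\Psi_s(\alpha,y,v)=(y-q_s,\ v-F_y(\alpha))\in\mathbb R^m.$$
Let $C\subset[0,1]\times\Omega$ be the set where $|\Psi_s|\le1$. It is bounded. By (3.3) and the definition of $\Delta$, its points satisfy
$$\max_zy_z\ge4,\qquad y_z>1\Rightarrow\operatorname{supp}\alpha\subset E^2[z],\qquad|v-F_y(\alpha)|\le1.\tag{3.4}$$
At a limit of such points, $y_z\ge2$ implies that $\alpha$ is carried by $\overline{E^2[z]}\subset E^3[z]$. So the limit lies in $[0,1]\times\Omega$, and $C$ is compact.

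Define $\kappa:\mathbb R^m\to S^m$ by $\kappa(w)=(\sin(\pi|w|)\,w/|w|,\ \cos\pi|w|)$ on the unit ball and $\kappa=*$ outside it. This map is $\pi$-Lipschitz. Identify $\mathbb R^m\cup\{\infty\}$ with $S^m$ so that $\kappa$ has degree one. Set $\Phi_s=\kappa\circ\Psi_s$ on $\Omega$ and $\Phi_s=*$ elsewhere. Compactness of $C$ makes this continuous on $[0,1]\times\mathcal P(E_0)\times S^m$. Put $\Phi=\Phi_0$.

**Step 4: the three properties.** For (a), we may assume that one of the two values is not $*$. By (3.4), conditions 1 and 2 then hold for both $\alpha$ and $\delta_x$. By (3.2) and (3.4), so does condition 3. The two values of $\Psi_0$ have the same first component, and their second components differ by at most $\varepsilon$.

For (b), both points lie in $N(y)$, and $|F_y(x)-F_y(x')|\le2$. Apply Step 1.

For (c), write $\Psi_1(\alpha,w)=w-G(\alpha,w)$, where $G=(\theta(\alpha),F_y(\alpha))$ is bounded and continuous on all of $\mathcal P(E_0)\times\mathbb R^m$. The inequality $|w-G|\le1$ implies conditions 1–3. Hence $\Phi_1=\kappa(w-G)$ everywhere. The maps $\kappa(w-sG)$ join $\Phi_1$ to $\kappa$, which is homotopic to the identity. ∎

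## 4. Locally embeddable actions

**Definition 4.1.** The action is *locally embeddable* if the following holds for every finite symmetric $F\ni1$ and every $\varepsilon>0$. There is a closed symmetric relation $R\supset R_F$ with all $R[x]$ finite. For each $z\in X$, the set $R^{12}[z]$ has an open neighbourhood $U$ such that, for every open $E\supset R$, some continuous $f:U\to\mathbb R^M$ satisfies
$$\begin{gathered}|f(gx)-f(x)|<\varepsilon\quad(g\in F;\ x,gx\in U),\\ |f(x)-f(x')|\le6\ \Longrightarrow\ (x,x')\in E.\end{gathered}\tag{4.1}$$

No compatibility between different neighbourhoods is required.

**Proposition 4.2.** *In each case of Theorem A, the action is locally embeddable.*

*Proof.* Fix $F$ and $\varepsilon$, and choose $\tau>0$ with $5\sqrt{3\tau}<\varepsilon$. For probability vectors $\mathfrak n,\mathfrak n'$, we will use
$$|5\sqrt{\mathfrak n}-5\sqrt{\mathfrak n'}|\le5\|\mathfrak n-\mathfrak n'\|_1^{1/2}.$$
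The left side equals $5\sqrt2>6$ when their supports are disjoint.

**Means.** Let $K\supset F$ be finite and symmetric. A *mean* on a subset $U$ of a $\Gamma$-space is a continuous map $\mathfrak m:U\to\operatorname{Prob}(K)$ with
$$\|\mathfrak m_{gx}-g\mathfrak m_x\|_1\le\tau\qquad(g\in F;\ x,gx\in U).$$
A mean on a finite subset of $X$ extends to a locally constant mean on a neighbourhood. Indeed, take disjoint neighbourhoods $U_a$ of its points, so small that for $g\in F$ the set $gU_a$ meets $U_{a'}$ only if $ga=a'$.

Suppose we have a mean on $U\subset X$ and an open $E\supset R_{K^2}$. Choose a finite partition of unity $\theta:X\to\operatorname{Prob}(I)$ so fine that $\theta_i(y)\theta_i(y')>0$ implies $(gy,g'y')\in E$ for all $g,g'\in K$. Put
$$\mathfrak n_x=\sum_{g\in K}\mathfrak m_x(g)\,\theta(g^{-1}x).\tag{4.2}$$
Then $\|\mathfrak n_{gx}-\mathfrak n_x\|_1\le\tau$ for $g\in F$ and $x,gx\in U$. If the supports of $\mathfrak n_x$ and $\mathfrak n_{x'}$ meet, then $(x,x')\in E$. Thus $f=5\sqrt{\mathfrak n}$ satisfies (4.1).

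**Case 1.** Property A provides a set $K$ and a mean $\mathfrak m$ on $\Gamma$ itself [BO, §5.1]. Given $z\in X$, average $k\mapsto\mathfrak m_{\gamma k}$ against a left-invariant mean on the amenable group $\Gamma_z$. The result depends only on $\gamma z$, and defines a mean on the orbit $\Gamma z$ with the same $K$. Take $R=R_{K^2}$. Restrict this mean to $R^{12}[z]=K^{24}z$, extend it to a neighbourhood, and apply (4.2).

**Case 2.** We first find a finite symmetric $K\supset F$ and a map $\psi:K^{12}\to\mathbb R^M$ such that, wherever defined,
$$|\psi(g\gamma)-\psi(\gamma)|<\varepsilon\ \ (g\in F),\qquad|\psi(\gamma)-\psi(\gamma')|\le6\Rightarrow\gamma'\gamma^{-1}\in K.\tag{4.3}$$
Use right-invariant metrics. If $\Gamma$ coarsely embeds in Hilbert space, rescale and restrict an embedding.

Suppose instead that $\Gamma$ is lacunary hyperbolic. By [OOS, Theorem 3.3], along a sequence $n\to\infty$ its word ball of radius $96n$ is isometric to a ball in a $\delta$-hyperbolic Cayley graph of uniformly bounded degree, with $\delta=o(n)$. In that graph we use a standard averaging argument (cf. [BO, §5.3]).

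Let $y^-$ be the vertex at distance $\min(3n,|y|)$ from $y$ on a chosen geodesic to 1. For $0\le k\le n$, put $S(x,k)=\{y^-:\operatorname{dist}(x,y)\le k\}$. By thinness of triangles, $S(x,n)$ lies within $\delta$ of a geodesic $[x,1]$. It also lies within $4n$ of $x$. Hence $\log|S(x,n)|=O(\delta+\log n)=o(n)$.

Let $\mathfrak n_x$ be the average of the uniform measures on $S(x,k)$ for $1\le k<n$. If $x,x'$ are adjacent, both $S(x,k)$ and $S(x',k)$ lie between $S(x,k-1)$ and $S(x,k+1)$. Therefore
$$\|\mathfrak n_x-\mathfrak n_{x'}\|_1\le\frac2{n-1}\sum_{k=1}^{n-1}\log\frac{|S(x,k+1)|}{|S(x,k-1)|}=o(1).$$
For large $n$, (4.3) holds with $\psi=5\sqrt{\mathfrak n}$ and $K$ the word ball of radius $8n$.

Now take $R=R_K$. By freeness, $z$ has an open neighbourhood $U_0$ whose translates by $K^{13}$ are pairwise disjoint. On $U=K^{12}U_0$, define
$$f(\gamma y)=\big(\psi(\gamma),\,5\sqrt{\theta(y)}\big)\qquad(\gamma\in K^{12},\ y\in U_0).$$
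This satisfies (4.1) if the partition of unity $\theta$ is fine enough for the given $E$.

**Case 3.** The action of $SL_2(\mathbb Z)$ on $\mathbb{RP}^1$ is topologically amenable [BO, §5.4]. So for some $K$ there is a mean $\mathfrak m$ on $\mathbb{RP}^1$. Put $L=K^{24}$. Let $q\geq1$ be a common multiple of the nonzero integers $\det(g-1)$ with $g\in L^6$. Let $Q$ be the $q$-torsion subgroup of $\mathbb T^2$, which is finite and invariant. Take $R=R_{K^2}\cup(Q\times Q)$.

Suppose $z\notin Q$, so that $R^{12}[z]=Lz$. Every $g\in L^6$ fixing $z$ has $\det(g-1)=0$, and is therefore unipotent. Two nontrivial unipotents in $SL_2(\mathbb R)$ whose product is unipotent have the same fixed line: put one in upper triangular form and compute the trace of the product. Thus the elements of $L^3$ fixing $z$ fix a common line $l$. The formula $\gamma z\mapsto\mathfrak m_{\gamma l}$, for $\gamma\in L$, is then a well-defined mean on $Lz$. Conclude as in case 1.

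Suppose $z\in Q$, so that $R^{12}[z]=Q$. Let $U$ be a union of small discs centred at the points $a\in Q$. Then $a+v\mapsto\mathfrak m_{\mathbb Rv}$ is a mean on $U\setminus Q$. Given $E$, define $\mathfrak n$ on this set by (4.2).

Choose a continuous $\lambda:X\to[0,1]$ such that $\lambda=1$ near $Q$, $\{\lambda>0\}^2\subset E$, and $|\lambda(gx)-\lambda(x)|\le\tau$ for $g\in F$. A slowly varying cutoff of $\log d(x,Q)$ does this, since each $g\in F$ changes that logarithm by a bounded amount. The probability vectors $\mathfrak n'_x=((1-\lambda(x))\mathfrak n_x,\lambda(x))$ extend continuously to $U$, and they vary by at most $3\tau$ under $F$. So $f=5\sqrt{\mathfrak n'}$ satisfies (4.1). ∎

**Proposition 4.3.** *Suppose the action is locally embeddable and $\nu$ is non-atomic. Let $F\ni1$ be finite and symmetric, and let $0<\varepsilon<1$. Then there exist*

* *a closed neighbourhood $E_0$ of $R_F$,*
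* *a unital C\*-algebra $D$ with projections $e_0,e_1$ such that $[e_1]-[e_0]$ has infinite order in $K_0(D)$,*
* *projections $b_\lambda(\alpha)\in D$ depending continuously on $(\lambda,\alpha)\in[0,1]\times\mathcal P(E_0)$,*

*such that, writing $b(x)=b_0(\delta_x)$,*
$$\|b_0(\alpha)-b(x)\|\le\varepsilon\ \ (x\in\operatorname{supp}\alpha),\qquad\Big\|\int_X(b(x)-e_0)^2\,d\nu\Big\|<\varepsilon^2,\qquad b_1\equiv e_1.\tag{4.4}$$

*Proof.* Apply Definition 4.1 with $\varepsilon/2$, obtaining $R$ and neighbourhoods $U_z$. Choose compact neighbourhoods $W_z\subset U_z$ of the finite sets $R^{12}[z]$ with $\nu(W_z)<\varepsilon^2$.

Let $E_\delta$ be the open $\delta$-neighbourhood of $R$. Since $R$ is compact, there is $\delta_z>0$ such that $E_{\delta_z}^{12}[z']\subset W_z$ whenever $d(z,z')<\delta_z$. Pass to a finite cover by these balls, with corresponding sets $W_1,\dots,W_n$. Put $E=E_\delta$, where $\delta$ is the least of their radii. Every $E^{12}[z]$ lies in some $W_i$.

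For this $E$, take maps $f_i$ as in (4.1). Restrict them to $W_i$ and extend them continuously to $X$. The compact sets
$$\{(x,x')\in W_i\times W_i:|f_i(x)-f_i(x')|\ge\varepsilon/2\}$$
miss $R_F$. Choose a closed neighbourhood $E_0\subset E$ of $R_F$ missing all of them. Lemma 3.1 now applies with $\varepsilon/2$ and gives a map $\Phi$.

Let $\beta(w)=\frac12(1+\sum_{i=1}^{m+1}w_i\gamma_i)$ be the Bott projection on $S^m$, where the $\gamma_i\in M_{2^{m/2}}(\mathbb C)$ are self-adjoint Clifford generators. It is $\frac12$-Lipschitz. Put $D=C(S^m,M_{2^{m/2}}(\mathbb C))$, $e_1=\beta$ and $e_0=\beta(*)$. Then $[e_1]-[e_0]$ generates $\widetilde K^0(S^m)\cong\mathbb Z$.

Define $b_0(\alpha)=\beta\circ\Phi(\alpha,\cdot)$, and let the homotopy in Lemma 3.1(c) define $b_\lambda$. Part (a) gives the first estimate in (4.4). By (b), for each $w$ the function $x\mapsto b(x)(w)-e_0$ vanishes outside some $W_i$. This gives the second estimate. ∎

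## 5. Proof of Theorem A

We prove the conclusion of Theorem A for every locally embeddable, strongly ergodic action with $\nu$ non-atomic. Tensor products are minimal, and $\mathcal K$ denotes the compact operators on $\mathcal H$. Write $\chi_t$ and $\chi_{\ge t}$ for the projections onto the indicated levels of $Z$. A continuous map $b:X\to D$ defines a multiplication operator in $B(\mathcal H)\otimes D$.

### 5.1. A commutator estimate

**Lemma 5.1.** *Let $b:X\to D$ be continuous, with $\|b\|\le1$ and $\|b(gx)-b(x)\|\le\varepsilon$ for $g\in B_r$. For all large $t$, every contraction $T$ of propagation at most $r$ satisfies*
$$\|[T,b]\chi_{\ge t}\|\le5|B_r|\varepsilon.$$
*The same holds for matrices of operators.*

*Proof.* Choose $\rho>0$ so that $b$ varies by at most $\varepsilon$ on sets of diameter $4\rho$. Choose a $\rho$-dense set $x_1,\dots,x_n$ in $X$. For $\tau$ uniformly distributed in $[\rho,2\rho]$, partition $X$ according to membership in the closed balls of radius $\tau$ about the $x_i$.

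Call $x$ *good* if, for every $g\in B_r$, the $\delta$-ball about $gx$ lies in a single cell. A given point is bad with probability at most $2n|B_r|\delta/\rho$. Fix $\delta>0$ making this at most $\varepsilon^2$.

Replace $T$ by $T\chi_{\ge t}$. By Lemma 2.1, for large $t$ a nonzero entry of $T$ from $x$ to $x'$ forces $d(x',gx)<\delta$ for some $g\in B_r$. Represent $D$ faithfully and fix a unit vector $\zeta$. By averaging, some $\tau$ gives $\|\chi_{\rm bad}\zeta\|\le\varepsilon$.

Enumerate $B_r=\{g_i\}$. Let $G_i$ be the set of good $x$ for which the cell of $g_ix$ differs from the cells of all $g_jx$ with $j<i$. Then
$$T\chi_{\rm good}=\sum_iT_i,\qquad T_i=\sum_{\text{cells }C}\chi_C\,T\,\chi_{G_i\cap g_i^{-1}C}.$$
The summands of $T_i$ have orthogonal domains and orthogonal ranges. On $C$, the map $b$ is within $\varepsilon$ of a constant. On $g_i^{-1}C$, it is within $2\varepsilon$ of the same constant. Thus $\|[T_i,b]\|\le3\varepsilon$, and $\|[T,b]\zeta\|\le3|B_r|\varepsilon+2\varepsilon$. ∎

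### 5.2. Classes in the image of assembly

Let $P=P_k(Z)$ be a Rips complex, viewed as the space of probability measures on $Z$ whose supports have diameter at most $k$. The Kantorovich metric makes it a proper metric space. Choose a Borel map $\operatorname{v}:P\to Z$ selecting a vertex of maximal weight. Decomposing an ample $P$-module along the fibres of $\operatorname{v}$ identifies it with $\mathcal H$, and identifies $C^*(P)$ with $C^*(Z)$.

Yu's localization algebra $C^*_L(P)$ is the closure of the bounded uniformly continuous functions $[1,\infty)\to C^*(P)$ whose propagation tends to zero. We use two standard facts [Y1; QR; WY, Chapters 6–7].

* Every class in the image of $\mu$ comes from $K_*(C_L^*(P_k(Z)))$, for some $k$, by evaluation at 1.
* If $a\in C^*_L(P)$ and $\phi$ is bounded and uniformly continuous on $P$, then $\|[a(s),\phi]\|\to0$.

A *localizing path* is a norm-continuous path of contractions $a:[0,\infty)\to M_N(C^*(Z)^+)$, with constant scalar part, whose restriction to $[1,\infty)$ lies in $M_N(C^*_L(P)^+)$.

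Fix such a path and a sufficiently small absolute constant $\eta>0$. All constants in $O(\eta)$ below are absolute. There is an integer $r\ge\max(k,1)$ such that every $a(s)$ is within $\eta$ of a contraction of propagation at most $r$ over $Z$. This follows from the definition for large $s$, and from compactness for the remaining $s$.

Apply Proposition 4.3 with $F=B_r$ and $\varepsilon=\eta/|B_r|$. Taking $\alpha=(\delta_x+\delta_{gx})/2$ in (4.4) gives $\|b(gx)-b(x)\|\le2\varepsilon$ for $g\in B_r$.

Forgetting levels defines a map $\varpi:P\to\operatorname{Prob}(X)$. It is uniformly continuous because $d(x,x')\le2d_\Gamma((x,t),(x',t'))$. Take $t_0$ large, and put $\chi=\chi_{\ge t_0}$ and $\chi'=\chi_{\ge t_0+3r}$. By Lemma 2.1, $\varpi$ takes values in $\mathcal P(E_0)$ wherever $\operatorname{v}$ has level at least $t_0$. Multiply by $b_\lambda\circ\varpi$ there, and by zero elsewhere. This gives a norm-continuous path of projections $\hat b_\lambda\in B(\mathcal H)\otimes D$, commuting with the level projections.

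For $t_0$ large, (4.4) gives
$$\hat b_1=\chi\otimes e_1,\qquad\|\hat b_0-\chi b\|\le\eta,\qquad\|(\hat b_0-1\otimes e_0)\,p\chi\|\le2\eta.\tag{5.1}$$
For the last estimate, note that $(b-1\otimes e_0)p$ is block diagonal over the levels. Its block at level $t$ has squared norm $\|\sum_z\nu(C_z)(b(z)-e_0)^2\|$, and these sums converge to the integral in (4.4).

We claim that, for $s_1$ large,
$$\|[a(s),\hat b_\lambda]\chi'\|=O(\eta)\quad\text{on the arc}\quad\mathcal L=([0,s_1]\times\{0\})\cup(\{s_1\}\times[0,1]).\tag{5.2}$$
For $\lambda=0$ and all $s$, this follows from Lemma 5.1 and (5.1). For the second segment, extend any $\phi\in C(\mathcal P(E_0))$ continuously to $\operatorname{Prob}(X)$. As $s\to\infty$, both $[a(s),\phi\circ\varpi]$ and $(1-\chi)a(s)\chi'$ tend to zero. Approximating $b_\lambda$ by finite sums of elementary tensors gives $[a(s),\hat b_\lambda]\chi'\to0$. The convergence is uniform in $\lambda$ by compactness. This proves (5.2).

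### 5.3. Sparse cones

Suppose $l[p]$ lies in the image of $\mu$, with $l\ge1$. After stabilization, there is a localizing path of projections $a(s)$ with
$$a(0)=1_j\oplus p^{\oplus l}\oplus0.$$
Here we make the scalar part a constant $\bar a$ by conjugating with a path of scalar unitaries.

Apply Section 5.2. Choose a level $t\ge t_0+3r$ at distance more than $r$ from every other level, and put $a_t(s)=\chi_ta(s)\chi_t$. Since $\|[a(s),\chi_t]\|\le2\eta$, this operator is a projection up to $O(\eta)$. By (5.2), so is $\hat b_\lambda a_t(s)\hat b_\lambda$ on $\mathcal L$.

Write $\langle\cdot\rangle$ for the spectral projection onto $(\frac12,\infty)$. The projections $\langle\hat b_\lambda a_t(s)\hat b_\lambda\rangle$ and $\bar a\chi_t\hat b_\lambda$ agree modulo $M_N(\mathcal K\otimes D)$. They therefore define a difference class in $K_0(D)$, which is constant along $\mathcal L$. We compute it at the two ends.

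At $(0,0)$, the summands $1_j$ cancel. By (5.1), $\hat b_0p\chi_t\hat b_0$ is within $O(\eta)$ of $p\chi_t\otimes e_0$. Since $p\chi_t$ has rank one, the class is $l[e_0]$.

At $(s_1,1)$, the class is $[e_1]$ times the relative index of $\langle a_t(s_1)\rangle$ and $\bar a\chi_t$. The relative index of $\langle a_t(s)\rangle$ and $\bar a\chi_t$ is independent of $s$, and equals $l$ at $s=0$. So the class is $l[e_1]$.

Thus $l([e_1]-[e_0])=0$, a contradiction.

### 5.4. The unified cone

Suppose $l[u]$ lies in the image of $\mu$, with $l\ge1$. Then there is a localizing path of unitaries $a(s)$ with scalar part 1 and $a(0)=u^{\oplus l}\oplus1$. Apply Section 5.2 and put
$$W(s,\lambda)=1+(a(s)-1)\hat b_\lambda.$$
Since $a(s)-1$ is locally compact, (5.2) shows that $[a(s),\hat b_\lambda]=O(\eta)$ modulo $M_N(\mathcal K\otimes D)$ on $\mathcal L$. So $W$ is almost unitary, hence invertible, in the quotient. Its index in $K_0(D)$ is constant along $\mathcal L$.

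At $(s_1,1)$, $W$ is congruent to the unitary $1+(a(s_1)-1)\otimes e_1$. The index is zero.

To compute the index at $(0,0)$, let $S_+$ be the unilateral shift along $\omega_1,\omega_2,\dots$, and let $S_-$ be the one along $\omega_0,\omega_{-1},\dots$. Their initial projections are $p$ and $p_-$, say. Modulo finite rank operators,
$$u-1=(S_+-p)+(S_-^*-p_-).$$
By (5.1), $1+(u-1)\hat b_0$ is within $O(\eta)$, in the quotient, of
$$1+(S_+-p)\otimes e_0+(S_-^*-p_-)\otimes b(x_0).$$
This partial isometry has kernel projection $\omega_0\omega_0^*\otimes b(x_0)$ and cokernel projection $\omega_1\omega_1^*\otimes e_0$. The path $b_\lambda(\delta_{x_0})$ joins $b(x_0)$ to $e_1$. So $W(0,0)$ has index $l([e_1]-[e_0])\ne0$, a contradiction. This proves Theorem A. ∎

## 6. Proof of Theorem B

We use coarse homotopy invariance in the following form [HR, BE]. Let $Y,Y'$ be proper metric spaces and let $\varphi:Y\to[0,\infty)$ be proper and Lipschitz. Let
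$$H:\{(y,s):0\le s\le\varphi(y)\}\to Y'$$
be a coarse map, that is, a controlled and proper one. Then $H(\cdot,0)$ and $H(\cdot,\varphi(\cdot))$ induce the same maps on $KX_*$ and on $K_*(C^*(\cdot))$.

### The action

Use coordinates in $[-\frac12,\frac12]$ on $\mathbb T^2$. Let $|z|$ be the sup-norm distance from $z$ to 0. The resulting metric is bi-Lipschitz equivalent to the flat one. The maps $T(x,y)=(x+y,y)$ and $J(x,y)=(-y,x)$ generate $SL_2(\mathbb Z)$. For $c\in\{1,3\}$, define
$$\phi_c(y)=\operatorname{dist}\big(|y|,\{c2^{-j}:j\in\mathbb Z\}\big),\qquad\sigma_c(x,y)=(x+\phi_c(y),y).$$
Each $\phi_c$ is even and 1-Lipschitz, so $\sigma_c$ is an area-preserving bi-Lipschitz homeomorphism of the torus. Let
$$\Gamma=\langle T,J,\sigma_1,\sigma_3\rangle,$$
with the word length. It has spectral gap because $SL_2(\mathbb Z)$ does [M, GG].

For $y\ne0$, a point $c2^{-j}$ nearest to $|y|$ satisfies
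$$\tfrac23|y|\le c2^{-j}\le\tfrac43|y|,\qquad\phi_c(y)=\pm y\pm c2^{-j},\qquad0\le\phi_c(y)\le\tfrac13|y|.\tag{6.1}$$
In particular, each generator changes $|z|$ by a factor of at most 2.

We will contract the torus along the tower of quotients $\mathbb T^2/\Lambda_k$, where $\Lambda_k=2^{-k}\mathbb Z^2/\mathbb Z^2$. The shears make each quotient appear inside the warped torus. For $k\ge3$, put
$$N_k=\{z:2^{-k}\le|z|\le4\cdot2^{-k}\},$$
and let $r_k(z)$ be the unique point of $z+\Lambda_k$ in $[2^{-k},2\cdot2^{-k})^2$. Write $z\sim z'$ to mean that $z'=gz$ with $\ell(g)$ bounded by an absolute constant.

**Lemma 6.1.** *If $z\in N_k$, then $z\sim r_k(z)$.*

*Proof.* Consider the horizontal circle at height $y\ne0$. By (6.1), words $T^{\pm1}\sigma_1$ and $T^{\pm1}\sigma_3$ translate this circle by $\pm2^{-i}$ and $\pm3\cdot2^{-j}$, where
$$\tfrac23|y|\le2^{-i}\le\tfrac43|y|,\qquad\tfrac29|y|\le2^{-j}\le\tfrac49|y|.$$
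The ratio $2^{-i}/2^{-j}$ is therefore 2 or 4. So $|3\cdot2^{-j}-2^{-i}|=2^{-j}$, and a word of length at most 4 translates the circle by $2^{-j}$.

If $2^{-k}\le|y|\le4\cdot2^{-k}$, then $j\in\{k,k+1,k+2\}$. Thus horizontal translation by $2^{-k}$ costs at most 16. Conjugating by $J$ gives the corresponding vertical statement.

One coordinate of $z\in N_k$ has absolute value at least $2^{-k}$. Move the other coordinate into $[2^{-k},2\cdot2^{-k})$ by at most five such translations. Then move the remaining coordinate in the same way. ∎

**Lemma 6.2.** *For every generator $g$ and every $z$, we have $r_k(gz)\sim r_k(z)$.*

*Proof.* By Lemma 6.1, it is enough to find $w\in z+\Lambda_k$ with $w,gw\in N_k$ and $gw\in gz+\Lambda_k$. For $g=T$ or $J$, take $w=r_k(z)$. The statement for inverses follows by symmetry.

Let $g=\sigma_c$ and $z=(x,y)$. If $|y|\le4\cdot2^{-k}$, take $w=(x',y)\in z+\Lambda_k$ with $2^{-k}\le x'<2\cdot2^{-k}$. This works because $0\le\phi_c(y)\le\frac43 2^{-k}$.

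If $|y|>4\cdot2^{-k}$, then the exponent in (6.1) satisfies $2^{-j}>\frac89 2^{-k}$, so $j\le k$. Hence $\sigma_cz\in T^{\pm1}z+\Lambda_k$, and $r_k(\sigma_cz)=r_k(T^{\pm1}z)\sim r_k(z)$. ∎

### The contraction

Set $h_0=h_1=h_2=\mathrm{id}$. For $k\ge3$, set
$$h_k(z)=\begin{cases}z,&|z|\le2\cdot2^{-k},\\ r_k(z),&|z|>2\cdot2^{-k}.\end{cases}$$
Then $|h_k(z)|\le2\cdot2^{-k}$. By Lemma 6.1,
$$h_k(z)\sim z\qquad\text{whenever }|z|\le4\cdot2^{-k}.\tag{6.2}$$

**Lemma 6.3.** *We have $h_k(z)\sim h_{k+1}(z)$. Moreover, there is an absolute constant $C$ such that*
$$d_\Gamma^t(h_kz,h_kz')\le C\big(1+d_\Gamma^t(z,z')\big)\qquad\text{for all }k,t,z,z'.$$

*Proof.* By (6.2), $h_3(z)\sim z$ for all $z$. Now let $k\ge3$. If $|z|\le2\cdot2^{-k}$, the first claim is (6.2) for $k+1$. Otherwise $h_kz\in N_{k+1}$ and $h_{k+1}z=r_{k+1}(h_kz)$, so Lemma 6.1 applies.

Next let $g$ be a generator. Either $|z|$ and $|gz|$ are both at most $4\cdot2^{-k}$, or both exceed $2\cdot2^{-k}$. By (6.2) or Lemma 6.2 respectively,
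$$h_k(gz)\sim h_k(z).\tag{6.3}$$

Now put $\delta=|z-z'|$. We claim that
$$d_\Gamma^t(h_kz,h_kz')\le O(1)+4t\delta.\tag{6.4}$$
If $\delta\ge2^{-k}$, this follows from $|h_k|\le2\cdot2^{-k}$. If $|z|$ and $|z'|$ are both at most $4\cdot2^{-k}$, it follows from (6.2). In the remaining case, $\delta<2^{-k}$ and $h_k=r_k$ at both points. Choose $w\in z+\Lambda_k$ in $[2\cdot2^{-k},3\cdot2^{-k})^2$, and put $w'=w+z'-z$. Both points lie in $N_k$, so $w\sim h_kz$ and $w'\sim h_kz'$. This proves (6.4).

A chain of cost $R$ has at most $R$ generator steps and, after merging, at most $R+1$ metric steps. Summing (6.3) and (6.4) along it proves the lemma. ∎

*Proof of Theorem B.* For $(z,t)\in\mathcal O^A$ and $0\le s\le t+3$, define
$$H((z,t),s)=(h_{\lfloor s\rfloor}(z),t).$$
This map is controlled by Lemma 6.3. It is proper because it preserves $t$. It starts at the identity. At $s=t+3$, its distance from $(0,t)$ is at most $t2^{-t-1}\le1$.

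Hence the isometric inclusion $A\to\mathcal O^A$, $t\mapsto(0,t)$, induces isomorphisms on both sides of $\mu$, with inverses induced by the projection to $A$. Closed subsets of $\mathbb R$ satisfy the coarse Baum–Connes conjecture [Y2], so $\mathcal O^A$ does too. For a ray, both sides vanish. ∎

*Proof of Corollary C.* Let $n=2^N$. On $(\mathbb Z/n)^2$, join $z=(x,y)$, where $|y|\le n/2$, to
$$z+(1,0),\quad z+(0,1),\quad Tz,\quad Jz,\quad(x+\lfloor\phi_1(y)\rfloor,y),\quad(x+\lfloor\phi_3(y)\rfloor,y).$$
The degree is at most 12. The first four kinds of edges already form Margulis's expander [M], so these graphs are expanders.

Since $n\phi_c(y/n)=\phi_c(y)$, rounding chains shows that $z\mapsto z/n$ is a quasi-isometry to $(\mathbb T^2,d^n_\Gamma)$, with constants independent of $N$. Apply Theorem B with $A=\{2^N:N\in\mathbb N\}$. ∎

By contrast, case 3 of Theorem A shows that the graphs with only the first four kinds of edges violate the conjecture.

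## 7. Essential freeness is not enough

The stabilizer hypothesis in Theorem A cannot be imposed only almost everywhere.

**Example 7.1.** Let the free group $F_2$ act by shifts on $[0,1]^{F_2}$, with product Lebesgue measure and the metric $\sup_g2^{-\ell(g)}|x_g-x'_g|$. This Bernoulli action is Lipschitz, essentially free, and has spectral gap. Multiplication by a scalar in $[0,1]$ is equivariant and 1-Lipschitz. Hence
$$H((x,t),s)=((1-s/t)x,t),\qquad0\le s\le t,$$
is a coarse homotopy. As in Section 6, every $\mathcal O^A$ satisfies the coarse Baum–Connes conjecture.

The Druţu–Nowak class can lie in the image of $\mu$ even for a smooth, essentially free action.

**Proposition 7.2.** *For $SL_n(\mathbb Z)\curvearrowright\mathbb T^n$ with $n\ge4$ and $A=\{2^N:N\in\mathbb N\}$, the class $[p]$ lies in the image of $\mu$.*

*Proof.* Let $I=[-\frac12,\frac12)^n$, and let $\zeta_j$ be the $L^2$-normalized indicator of $2^{-j}I$. The action $SL_n(\mathbb Z)\curvearrowright\mathbb R^n$ is ergodic and has Zimmer's property (T) [PV], so it is strongly ergodic. Apply Theorem 2.2 to a Gaussian measure, and multiply on both sides by bounded functions supported in $I$. This shows that $\zeta_1\zeta_0^*$ is a norm limit of operators on $L^2(I)$ of finite dynamical propagation.

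Dilations commute with the action. So all the operators $\zeta_{j+1}\zeta_j^*$ have such approximations, with bounds uniform in $j\ge0$. The same bounds hold on $L^2(\mathbb T^n)=L^2(I)$.

At level $t=2^N$, use the partition into dyadic cubes of side $2^{-N-1}$. Then $V_t$ identifies $\zeta_0,\dots,\zeta_N$ with unit vectors in $\ell^2(Z_t)$, and $\zeta_0$ with $\xi_t$. With matrix units $e_{ij}$, the operator
$$\bigoplus_N\sum_{j=0}^{N-1}\zeta_{j+1}\zeta_j^*\otimes e_{j+1,j}$$
is a partial isometry in $C^*(Z)$. Cancelling the common part of its initial and final projections gives
$$[p]=\Big[\bigoplus_N\zeta_N\zeta_N^*\otimes e_{NN}\Big].$$
At level $2^N$, the support of $\zeta_N$ has uniformly bounded diameter. So this class is the index of the zero-cycle with one point on each level. ∎
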